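# Half-integral multiflows in Eulerian networks: a proof of Karzanov's fractionality conjectures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that if the tight span of a terminal weight has dimension at most two, then the weighted maximum multiflow problem has a half-integral optimal solution in every Eulerian network. This is best possible, and the best previous result was Hirai's 1/12-integrality theorem. It follows that the fractionality of every rational terminal weight is 1, 2, 4 or infinite. We deduce Karzanov's conjectures on maximum multiflows and on the demand graph $K_3+K_3$.

## 1. Introduction

Let $G$ be an undirected graph with nonnegative integer edge capacities, and let $S$ be a set of terminals. The degree of a node is the total capacity incident with it. We call $G$ *Eulerian* if all degrees are even.

A *multiflow* assigns nonnegative weights to paths between distinct terminals, subject to the capacities. Let $\mu:S\times S\to\mathbb Q_{\ge0}$ be symmetric with zero diagonal. The *$\mu$-problem* asks for a multiflow of maximum value, where a unit of flow between $s$ and $t$ has value $\mu(s,t)$. The *fractionality* of $\mu$ is the least $k$ such that every instance has a $1/k$-integral optimum. It is infinite if there is no such $k$.

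The *tight span* $T=T_\mu$ is the set of minimal points of
$$P=\{p\in\mathbb R^S:\ p(s)+p(t)\ge\mu(s,t)\text{ for all }s,t\in S\}.$$

### Previous results

If $\mu$ is the indicator of the edge set of a graph $H$, we obtain the maximum multiflow problem with commodity graph $H$. For $H$ without isolated vertices, Karzanov [6] proved that finite fractionality requires the following property.

**(P)** Any three distinct, pairwise intersecting maximal stable sets $A,B,C$ of $H$ satisfy $A\cap B=B\cap C=C\cap A$.

He conjectured that (P) implies quarter-integrality; see [6, 7, 10]. For general weights, Hirai proved that the fractionality is infinite if $\dim T\ge3$ [2]. He also proved that Eulerian instances have $1/12$-integral optima if $\dim T\le2$ [4]. This gives the bound 24 on finite fractionality.

In the *feasibility problem*, integer demands are prescribed on the edges of $H$. The *Euler condition* requires capacity plus demand to be even at every node. If $H$ has three disjoint edges, the denominators are unbounded [9]. For all other demand graphs except two disjoint triangles, $K_3+K_3$, feasibility and the Euler condition give an integral solution; see [5, 9, 10]. Karzanov [7] conjectured half-integrality in the remaining case. Hirai [3] proved $1/12$-integrality.

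Vanetik's preprint [11] claims the statement of Corollary 3 below. Its argument starts from a quarter-integral optimum. The reduction offered for this assumption is to double the capacities, which does not remove odd denominators. We therefore do not use that claim.

### New results

**Theorem 1.** *If $\dim T_\mu\le2$, the $\mu$-problem has a half-integral optimum in every Eulerian graph. Hence it has a quarter-integral optimum for all integer capacities.*

**Corollary 2.** *The fractionality of $\mu$ is 1 if $T_\mu$ is a point or a path, and infinite if $\dim T_\mu\ge3$. In all other cases it is 2 or 4.*

**Corollary 3.** *If $H$ satisfies (P) and all nonterminals have even degree, there is a half-integral maximum multiflow for $H$.*

**Corollary 4.** *A feasible instance with demand graph $K_3+K_3$ that satisfies the Euler condition has a half-integral solution.*

Section 7 shows that the denominators in Theorem 1 and Corollaries 3 and 4 are best possible.

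### Method

We use tight-span duality and grid rounding [1, 2, 8]. We also use Hirai's method of splitting off while updating a dual optimum [3, 4], which builds on [5]. Sections 2–4 adapt these ideas, with proofs.

The method replaces a node of degree four by two nodes joined by a bridge of least possible capacity. This capacity can be $1/2$ or $2/3$, which destroys the parity needed for half-integrality. Our main new step is to delete such a bridge and attach two artificial terminal edges of capacity $1/2$ at each of its ends. We choose them so that, after solving the smaller problem, the four paths that use them can be reconnected in pairs without loss.

## 2. The tight span

In Sections 2–6 we assume that $\mu\ne0$ and $\dim T\le2$. After scaling, all values of $\mu$ are multiples of 8. The norm $\|\cdot\|$ is the maximum norm on $\mathbb R^S$.

For $p\in P$, let $K(p)$ be the graph on $S$ whose edges, including loops, are the pairs $st$ with $p(s)+p(t)=\mu(s,t)$. Write $\Gamma_p(s)$ for the neighbourhood of $s$. A terminal $s$ is *positive* at $p$ if $p(s)>0$, that is, if it has no loop. A component is *positive* if it contains a positive terminal. A *stable* set contains no edge and no loop.

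A point $p\in P$ lies in $T$ exactly when every $\Gamma_p(s)$ is nonempty. Thus $T$ is a union of bounded faces of $P$. The dimension of the smallest face containing $p$ is the number of bipartite components of $K(p)$.

Lowering the coordinates as far as possible, one at a time in a fixed order, defines a 1-Lipschitz retraction $\pi:P\to T$ with $\pi(p)\le p$. In particular, $\pi$ maps the segment between two points of $T$ to a geodesic in $T$.

For $p,q\in T$, the inequality $q(t)\ge\mu(s,t)-q(s)$ gives
$$p(s)-q(s)=\|p-q\|,\quad st\in K(p)\quad\Longrightarrow\quad q(t)-p(t)=\|p-q\|.\tag{1}$$

**Lemma 2.1.** *Let $p\in T$, and let $\{t_1,\dots,t_k\}$ be stable in $K(p)$. If $\Gamma_p(t_j)\not\subseteq\bigcup_{i<j}\Gamma_p(t_i)$ for every $j$, then $p$ lies in a face of $T$ of dimension at least $k$.*

*Proof.* Take small $\varepsilon_1>\dots>\varepsilon_k>0$. Lower $p(t_j)$ by $\varepsilon_j$. For $s\in\bigcup_j\Gamma_p(t_j)$, raise $p(s)$ by $\varepsilon_j$, where $j$ is least with $s\in\Gamma_p(t_j)$.

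The new point lies in $P$, and each $t_j$ still has a neighbour. So $\pi$ does not change its $t_j$-coordinates. Every neighbourhood of $p$ in $T$ therefore has a $k$-dimensional projection. ∎

**Lemma 2.2.** *Suppose that $K(p)$ has two positive components, or that $p\in T$ lies in no 2-face. Then nonadjacent positive terminals in the same component have the same neighbourhood. In particular, bipartite components are complete bipartite.*

*Proof.* Otherwise apply Lemma 2.1 to the two terminals in a suitable order. In the first case, append a positive terminal from the other component. ∎

### Charts

Let $p$ be in the relative interior of a maximal face $F$. By Lemma 2.1, $K(p)$ has at most $\dim F$ positive components. These are therefore exactly its bipartite components, and all other terminals vanish on $F$.

If $\dim F=2$, choose $s_1,s_2$ in the two bipartite components. Define *chart coordinates* $x,y$ by $p(s_1)=x+y$ and $p(s_2)=x-y$. On $F$, each $p(s)$ is then identically zero or of the form $8k\pm x\pm y$ with $k\in\mathbb Z$. Distance on $F$ is $|\Delta x|+|\Delta y|$. The face is defined by inequalities of the forms
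$$\pm x\ge4k,\qquad \pm y\ge4k,\qquad \pm x\pm y\ge4k\qquad(k\in\mathbb Z).\tag{2}$$
If $\dim F=1$, use the single chart coordinate $x=p(s_1)$. In both cases, vertices have even integer chart coordinates.

An edge of a 2-face is *axial* if $x$ or $y$ is constant on it, and *diagonal* otherwise. This does not depend on the face: the edge is diagonal exactly when some $p(s)$ is a nonzero constant on it.

Suppose $p(s)$ is nonconstant on the edge. On an axial edge, the chart coordinates are $0$ and $\pm p(s)$ modulo 2. On a diagonal edge, both are $\pm p(s)/2$ modulo 2. So charts agree on common edges up to permutations, sign changes and even translations.

The *height* of a chart coordinate is its distance from $2\mathbb Z$. The following classification is independent of the chart. A point is

- a *lattice point* if all its chart coordinates are integers;
- *free* if none is an integer;
- *mixed* otherwise.

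Being free and being non-lattice are open conditions. A free point lies in the relative interior of a maximal face or of a diagonal edge. A mixed point lies in the relative interior of a 2-face or of an axial edge.

### Directions

A *direction* at $p$ is a vector $\delta\in\mathbb R^S$ such that $p+\varepsilon\delta$ stays in one maximal face for small $\varepsilon\ge0$, with each chart coordinate changing at rate $0$ or $\pm1$. Then $\|\delta\|$ is the number of moving chart coordinates, and
$$\delta(s)\equiv\|\delta\|\pmod 2\quad\text{if $s$ is positive at $p$ or at $p+\varepsilon\delta$.}\tag{3}$$
Every edge $st$ of $K(p)$ satisfies $\delta(s)+\delta(t)\ge0$. For small $\varepsilon>0$, the graph $K(p+\varepsilon\delta)$ consists of the edges where equality holds. Put
$$A(\delta)=\{s:\delta(s)<0\},\qquad B(\delta)=\{s:\delta(s)>0\},\qquad C(\delta)=\{s:\delta(s)=0<p(s)\}.$$
The set $A(\delta)$ is stable in $K(p)$, and its neighbours lie in $B(\delta)$.

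**Lemma 2.3.** *If $\|\delta\|=2$, then $\Gamma_p(s)=B(\delta)$ for all $s\in A(\delta)$. Moreover, $C(\delta)$ is nonempty, and nonadjacency in $K(p)$ is an equivalence relation on it.*

*Proof.* In a 2-face containing $p+\varepsilon\delta$, the vector $\delta$ is $\pm2$ on one bipartite component and zero on the other. Thus $K(p+\varepsilon\delta)$ has two positive components. One is bipartite with sides $A(\delta)$ and $B(\delta)$. The positive terminals of the other form $C(\delta)$. Apply Lemma 2.2. ∎

At a mixed point $q$, exactly two nonzero directions $\pm\xi$ move only the nonintegral coordinate. We call them *sliding*. There is also at least one nonzero direction $\eta$ that moves only the integral coordinate. We call such directions *opening*.

Fix $\xi$. An *$\eta$-pair* consists of $b_1,b_2\in B(\xi)$ with $\eta(b_1)=1$ and $\eta(b_2)=-1$. A *pair for $(q,\xi)$* is an $\eta$-pair for some opening direction $\eta$.

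**Lemma 2.4.** *An $\eta$-pair exists for every opening direction $\eta$. Each $\eta$-pair has the following properties.*

1. *For every opening direction $\eta'$ at $q$, we have $\eta'(b_1)+\eta'(b_2)\ge0$.*
2. *If $s_ib_i\in K(q+\varepsilon\eta)$ for $i=1,2$, then $s_1,s_2\in A(\xi)$, and every member of $B(\xi)$ is adjacent in $K(q)$ to $s_1$ or $s_2$.*

*Proof.* The point $q+\varepsilon\eta$ is interior to a 2-face. Its two positive components are complete bipartite. Their four sides correspond to the four sign patterns of $(\xi(s),\eta(s))$, with opposite patterns joined.

This proves existence and property 2. It also shows that each member of $A(\xi)$ is adjacent to $b_1$ or $b_2$. Any $\eta'$ equals $-1$ on some member of $A(\xi)$, and hence equals $+1$ on $b_1$ or $b_2$. ∎

## 3. Networks and moves

A *network* $N$ is a capacitated multigraph together with capacitated *legs*. A leg has one end at a node and carries a label in $S$. Edges and legs are called *items*. Degrees count legs once and loops twice.

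A *walk* begins and ends with a leg, and its *ends* are the labels of these legs. We allow walks in multiflows, since they can be shortened to paths. Write $\operatorname{val}(N)$ for the optimal value.

A *potential* $\rho$ assigns a point $\rho_v\in T$ to each node. We call $v$ lattice, mixed or free according to the type of $\rho_v$. An edge $uv$ has length $\|\rho_u-\rho_v\|$, and a leg at $v$ labelled $s$ has length $\rho_v(s)$. The *cost* of $\rho$ is the sum of capacity times length over all items.

The part of a walk between its end $s$ and a node $v$ has length at least $\rho_v(s)$. Hence every cost is at least $\operatorname{val}(N)$.

Equality is attained. Take optimal lengths in the linear programming dual, and let $\rho_v(s)$ be the distance to $v$ from the legs labelled $s$, truncated at $\max\mu$. Then $\rho_v\in P$, and we apply $\pi$.

For an optimal multiflow and an optimal potential, complementary slackness says:

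**(CS)** Items of positive length are saturated. If a walk with ends $s,t$ visits $v$, then $st\in K(\rho_v)$, and its part from $s$ to that visit has length $\rho_v(s)$.

In particular, no such walk contains a closed subwalk of positive length. If all legs have positive length, the ends of a walk are positive at every node it visits.

A *move* at $\rho$ is a family of directions $\delta_v$ at the points $\rho_v$ such that:

- all moving chart coordinates have the same height, called the *level* of the move;
- their heights all increase or all decrease.

A move is *opening* if its level is 0 or 1, and *sliding* otherwise. There are finitely many moves at $\rho$. The *slope* of a move is the right derivative of the cost of $\rho+\varepsilon\delta$ at $\varepsilon=0$. A move of slope zero is *tight*.

To *apply* a move means to replace $\rho$ by $\rho+\varepsilon\delta$ for sufficiently small $\varepsilon>0$. Free nodes stay free, no new lattice node appears, and positive lengths stay positive. Applying a tight move preserves optimality.

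**Lemma 3.1.** *A potential is optimal if and only if no move has negative slope.*

*Proof.* Necessity is clear. For sufficiency we use random rounding.

Take a finite subset of $[0,1]$ containing 0 and 1. In each gap between consecutive points choose a uniformly distributed threshold; the thresholds need not be independent. Round each number to the end of its gap on the same side of the threshold. Extend this to an odd nondecreasing function $\varphi$ with $\varphi(x+2)=\varphi(x)+2$. Then $\mathbb E\varphi(x)=x$, and monotonicity gives $\mathbb E|\varphi(x)-\varphi(y)|=|x-y|$.

By (2) and the compatibility of charts, applying $\varphi$ to chart coordinates defines a map $\Phi:T\to T$ preserving every maximal face. We have $\mathbb E\Phi(p)=p$ and
$$\mathbb E\|\Phi(p)-\Phi(q)\|\le\|p-q\|.$$
The inequality is immediate within a face. In general, choose successive points on a geodesic so that consecutive ones share a face. Thus rounding does not increase expected cost.

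Suppose $\rho$ is not optimal. Let $\Lambda$ consist of 0, 1 and all heights occurring in $\rho$. Choose $\varepsilon$ smaller than a third of every gap of $\Lambda$, and so small that the cost along every move is affine on $[0,\varepsilon]$. Round to $(\Lambda+\{0,\pm\varepsilon\})\cap[0,1]$.

Let $n$ be the number of gaps of this set that have an end in $\Lambda$. Couple their thresholds so that at most one is at distance less than $\varepsilon/n$ from $\Lambda$.

By convexity and the retraction $\pi$, there are cheaper potentials $\sigma$ arbitrarily close to $\rho$. Take one within $\varepsilon/n$, and so close that every face containing $\sigma_v$ contains $\rho_v$. Every rounding of $\sigma$ is then $\rho+\varepsilon\delta$ for a move $\delta$. Some rounding is cheaper than $\rho$. ∎

**Lemma 3.2.** *Suppose all legs have positive length.*

1. *A move has even slope if every node it moves has even degree and only items of integer capacity.*
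2. *Every slope is an integer if all capacities are half-integral and all degrees are integers.*

*Proof.* By (3), the length of a leg at $v$ has slope congruent to $\|\delta_v\|$ modulo 2.

We claim that the length of an edge $uv$ has slope congruent to $\|\delta_u\|+\|\delta_v\|$. This is clear if its ends stay together. Otherwise apply (1) to the moved points. After interchanging $u,v$ if necessary, the slope is
$$\delta_v(t)-\delta_u(t)=\delta_v(t)+\delta_u(s),$$
where $s$ and $t$ are positive at the moved positions of $u$ and $v$, respectively. The claim follows from (3).

Summing over items proves the first assertion. Doubling the capacities proves the second. ∎

Call $(N,\rho)$ *admissible* if:

- $\rho$ is optimal and all legs have positive length;
- all capacities are half-integral and all degrees are integers;
- every non-free node has even degree and only items of integer capacity.

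We will prove the following statement.

**Theorem 3.3.** *Every admissible network has a half-integral optimal multiflow.*

A node is *quartic* if it has exactly four item ends, each of capacity 1. Call an admissible network *standard* if all its non-free nodes are quartic.

A node of even degree $n$ with integer capacities can be replaced by quartic nodes as follows. First divide its items into unit items.

If $n\ge6$, extend these items to $n$ lines, each two of which cross at one new node. Join the far ends of the lines in pairs. Flow between two of the original items can follow their lines to the crossing. Give all new nodes the old position.

If $n=2$, suppress the node. A loop is discarded, and two legs form a unit walk that we set aside. Otherwise the two items merge. By optimality, the merged length is the sum of the old lengths, so legs stay positive. Isolated nodes are deleted.

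These operations preserve optimality. An optimal multiflow in the new network, together with the walks set aside, *projects* to an optimal multiflow in the old one with the same weights. So it suffices to treat standard networks.

## 4. Forks

In this section $\rho$ is optimal, all legs have positive length, and $v$ is quartic. Put $p=\rho_v$ and number the item ends at $v$ from 1 to 4.

A *fork* is one of the three partitions of these ends into two pairs. For a fork $\tau=12|34$, form $N^\tau(c)$ by replacing $v$ with a node $v'$ carrying ends 1, 2 and a node $v''$ carrying ends 3, 4. Join them by a *bridge* of capacity $c$, and place both at $p$. Let $c_\tau$ be the least $c\ge0$ for which this potential is optimal. If $c_\tau=0$, we can *split off* $v$ by passing to $N^\tau(0)$ and suppressing $v',v''$.

For a multiflow $f$, let $f_{ij}$ be the total weight of passages through $v$ between ends $i$ and $j$. Its *load* on $12|34$ is $f_{13}+f_{14}+f_{23}+f_{24}$. Thus $c_\tau$ is the least load of an optimal multiflow on $\tau$. The three loads sum to at most 4, so
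$$\min_\tau c_\tau\le4/3.\tag{4}$$

For a move $\delta$ in the forked network, write $\delta',\delta''$ for its directions at $v',v''$. Put $D=\|\delta'-\delta''\|$, and let $g$ be its slope in $N^\tau(0)$. If $c_\tau>0$, Lemma 3.1 gives a *critical move*, meaning one with
$$D>0,\qquad g+c_\tau D=0.$$

Apply (CS) after a critical move. In an optimal multiflow with load $c_\tau$, each walk crosses the bridge at most once. If it runs from $s$ through $v'$ and then across the bridge to $t$, then
$$s,t\text{ are positive at }p,\qquad st\in K(p),\qquad \delta''(s)-\delta'(s)=D=\delta'(t)-\delta''(t).\tag{5}$$
Call the move *exchangeable* if $s\tilde t\in K(p)$ whenever $(s,t)$ and $(\tilde s,\tilde t)$ satisfy (5). In that case the crossing walks can be cut at the bridge and rejoined across it arbitrarily, without changing the value.

**Lemma 4.1.** *Suppose $c=\min_\tau c_\tau\ge1$, and every fork with $c_\tau=c$ has an exchangeable critical move. Then all three $c_\tau$ equal 1. After renumbering, some optimal multiflow has $f_{12}=f_{13}=f_{23}=1/2$ and does not use end 4.*

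*Moreover, take any critical move of any fork, and let $v''$ be the node carrying end 4. There is an edge $s_1s_2$ of $K(p)$ between positive terminals such that*
$$\delta''(s_i)-\delta'(s_i)=D\quad(i=1,2),\qquad \delta''(s_1)+\delta''(s_2)=2D.$$

*Proof.* Let $\tau=12|34$ attain the minimum, and take an optimal multiflow of paths in $N^\tau(c)$. Exchange 14-passages with 23-passages until one kind disappears. By symmetry assume $f_{14}=0$. The loads on $\tau$ and $\tau'=13|24$ now sum to
$$(f_{12}+f_{23}+f_{24})+(f_{13}+f_{23}+f_{34})\le2.\tag{6}$$
So both loads equal $c=1$.

Each walk therefore crosses each of $\tau,\tau'$ at most once. Every passage crosses at least one of them, so a walk with two passages crosses both. Shortcutting between its visits to $v$ increases neither load. We may thus assume that each walk visits $v$ at most once, and then arrange $f_{14}=0$ again. Equality in (6) gives
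$$f_{12}=f_{13}=a,\qquad f_{24}=f_{34}=b,\qquad f_{23}=1-a-b,$$
with $a,b\le1/2$.

Exchange an amount $\min(a,b)$ of 13-passages with 24-passages across $\tau$. Exchange the same amount of 12-passages with 34-passages across $\tau'$. The resulting load on $14|23$ is $2|a-b|$, and it must be at least 1. Hence $\{a,b\}=\{0,1/2\}$, which proves the first part.

For the second part, by symmetry consider $12|34$. Take a 12-walk, with end $s_i$ on the side of item end $i$. An exchange with a 13-walk across $14|23$ preserves all $f_{ij}$ and makes $s_1$ the first end of a 13-walk. So (5) gives $\delta''(s_1)-\delta'(s_1)=D$. The same holds for $s_2$. Finally, (CS) for the original 12-walk gives $\delta'(s_1)+\delta'(s_2)=0$. ∎

**Lemma 4.2.** *Let $v$ be free. Suppose that every node sharing a coordinate height with $v$ has even degree and only items of integer capacity. Then $c_\tau=0$ for some fork $\tau$.*

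*Proof.* Suppose not, and consider a critical move. It is sliding, and $g$ is even by Lemma 3.2.

If only one chart coordinate of $p$ is at the level of the move, then $p$ is interior to a maximal face and $D=1$.

Otherwise, let $d$ move both coordinates in the sense prescribed by the move. If $p$ is on a diagonal edge, then $d$ is parallel to that edge. Hence $d$ is independent of the chart, and $d(s)+d(t)=0$ on $K(p)$. This graph has two positive components, with $d=\pm2$ on the first and $d=0$ on the second. Every norm-one direction allowed in the move equals $d/2$ on the first component.

It follows that $D\le2$. If $D=2$, there are two possibilities:

- $\{\delta',\delta''\}=\{0,d\}$. The terminals $s$ in (5) then lie on one side of the first component.
- Both directions have norm 1. These terminals then lie in the second component and in $A(\delta')$.

In either case they have equal neighbourhoods by Lemma 2.2, so the move is exchangeable.

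Every $c_\tau=-g/D$ is thus an integer. By (4) the minimum is 1, and its critical moves have $D=2$. Lemma 4.1 gives $\delta''(s_1)+\delta''(s_2)=4$ on an edge of $K(p)$. This forces $\delta''=d$, a contradiction. ∎

## 5. Removing mixed nodes

We need to remove mixed nodes while controlling the walks that use certain artificial legs.

A *pending node* is a mixed node $v$ with a specified sliding direction $\xi_v$, two unit item ends, and two further legs of capacity $1/2$. These legs are its *probes*. Their labels may be any pair for $(\rho_v,\xi_v)$. A *partner* of a probe is the other end of a walk that begins with it.

**Lemma 5.1.** *Suppose $(N,\rho)$ is standard, except that it may have pending nodes at pairwise distinct positions. Suppose $\rho$ is optimal for every choice of their pairs.*

*Then, for some choice of pairs, there is a standard $(N^*,\rho^*)$ with no mixed nodes and no more lattice nodes than $N$, whose optimal multiflows project to optimal multiflows of $N$. In these multiflows, any partners $s_1,s_2$ of the two probes at a pending node $v$ satisfy*
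$$s_1,s_2\in A(\xi_v),\qquad B(\xi_v)\subseteq\Gamma_{\rho_v}(s_1)\cup\Gamma_{\rho_v}(s_2).\tag{7}$$

*Proof.* Let $g^\circ$ denote slope with the probes of the pending nodes omitted. It is even on opening moves. Slopes of sliding moves do not depend on the chosen pairs. By Lemmas 2.4 and 3.1, the optimality hypothesis is equivalent to two conditions: sliding moves have nonnegative slope, and opening moves have $g^\circ\ge0$.

Suppose an opening move $\gamma$ has $g^\circ=0$. At each pending node $v$ that it moves, fix a $\gamma_v$-pair. The move is then tight for every choice of the remaining pairs, and we can apply it. The moved pending nodes become free and cease to be pending. The hypothesis persists, and (CS) and Lemma 2.4 guarantee (7) for those nodes.

It therefore suffices to show that, while a mixed node exists, we can reduce the number of non-free nodes.

*Case 1: some mixed node $w$ is not pending.* Let $\xi$ be a sliding direction at $\rho_w$. Fix any pairs and an optimal multiflow of paths. For each item end $i$ at $w$, let $\phi_i$ be the sum of $\text{weight}\cdot\xi(s)$ over paths using that end, where $s$ is the terminal reached from $w$ through it. Then $|\phi_i|\le1$ and $\sum_i\phi_i=0$. Consequently
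$$|\phi_1+\phi_2|+|\phi_1+\phi_3|+|\phi_1+\phi_4|=2\max_i|\phi_i|\le2.$$
Choose a fork $\tau=12|34$ with $|\phi_1+\phi_2|\le2/3$.

A sliding move in $N^\tau(0)$ has directions $\lambda'\xi,\lambda''\xi$ at $w',w''$, with $|\lambda'-\lambda''|\le1$. Cut the paths at $w$. After the move, a piece from $s$ to $w'$ has length at least $\rho_w(s)+\varepsilon\lambda'\xi(s)$, and similarly for $w''$. The cost is therefore at least
$$\operatorname{val}(N)+\varepsilon(\lambda'-\lambda'')(\phi_1+\phi_2).$$
So the slope is at least $-2/3$. It is an integer by Lemma 3.2, and hence is nonnegative.

Now consider opening moves $\gamma$ in $N^\tau(0)$. They have $D=\|\gamma'-\gamma''\|\le2$. One of the following applies.

- All have $g^\circ\ge0$. Split off $w$.
- All have $g^\circ+D\ge0$, but one has $g^\circ<0$. That move has $g^\circ=-2$ and $D=2$. Pass to $N^\tau(1)$ and apply it. Both $w'$ and $w''$ become free.
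- Some move has $g^\circ+D<0$. Then $D\in\{1,2\}$, and evenness gives $g^\circ\le-2D$. Give both $w',w''$ the same nonzero direction, chosen from $\gamma',\gamma''$. This raises $g^\circ$ by at most $2D$. We obtain an opening move of $N$ with $g^\circ=0$, which makes $w$ free.

*Case 2: all mixed nodes are pending.* Let $v$ be one, and put $q=\rho_v$. No other node is at $q$.

Move $v$ alone in direction $\xi_v$ or $-\xi_v$. The probes contribute $\pm1$ to the slope, and the other two item ends contribute an even number. Both slopes are therefore odd, and hence positive. So the length of some edge $vz$ has slope $+1$ in both directions.

Take $m\ne q$ close to $q$ on a geodesic from $q$ to $\rho_z$. In a chart containing both, write $m-q=(a,b)$, with the nonintegral coordinate first. Distance to $\rho_z$ is a maximum of affine functions. Among those attaining the maximum at $q$, one has gradient $(1,\pm1)$ and one has gradient $(-1,\pm1)$. Both must decrease by $|a|+|b|$ between $q$ and $m$. This forces $a=0$.

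Thus an opening direction at $q$ shortens $vz$ at rate 1. The other unit item grows at rate at most 1. Moving $v$ alone in this direction has $g^\circ=0$ and makes $v$ free. ∎

## 6. Proof of Theorem 3.3

Let $(N,\rho)$ be standard. We use induction on the number of lattice nodes.

If there are none, Lemma 5.1 lets us assume that all nodes are free. Double the capacities and make all nodes quartic. By Lemma 4.2, they can be split off one at a time. This gives an integral optimum of the doubled network, as required.

Now let $v$ be a lattice node. Put $p=\rho_v$ and $c=\min_\tau c_\tau$, and call a fork *minimal* if $c_\tau=c$. If $c=0$, split off $v$ and use induction.

Otherwise, critical moves are opening, so $g$ is even. Also $D\le4$, and $D\equiv\|\delta'\|+\|\delta''\|\pmod2$ by the proof of Lemma 3.2. By (4),
$$c\in\{1/2,\ 2/3,\ 1,\ 4/3\}.$$

Suppose $c_\tau=1$ for some fork, and one or two successive tight moves in $N^\tau(1)$ make both $v'$ and $v''$ free. The resulting network is standard and induction applies. **We assume from now on that this does not happen.**

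Call a critical move *opposite* if $g=-2$ and either

- $D\ge3$; or
- $\|\delta'\|=\|\delta''\|=1$ and $A(\delta')\cap A(\delta'')=\emptyset$.

### 6.1. No minimal fork has an opposite move

Here $c\ge1$. We first check that all critical moves of minimal forks are exchangeable. Up to order, the norms of their two directions are $(0,2)$, $(1,2)$ or $(1,1)$, with $D=2$, $3$ or $2$, respectively.

In the first two cases, assume $\|\delta''\|=2$. Every $t$ in (5) lies in $A(\delta'')$, and Lemma 2.3 gives exchangeability.

In the third case, take $t_0\in A(\delta')\cap A(\delta'')$. Let $(s,t)$ and $(\tilde s,\tilde t)$ satisfy (5). Then $t_0,s,\tilde s\in A(\delta')$ and $t_0,t,\tilde t\in A(\delta'')$. If $s\tilde t\notin K(p)$, Lemma 2.1 applied to $t_0,s,\tilde s$ gives $\dim T\ge3$. So this move is also exchangeable.

Lemma 4.1 now gives $c=1$ and an optimum with $f_{12}=f_{13}=f_{23}=1/2$. The unused end 4 belongs to an edge $vu$ of length zero, with $u\ne v$.

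For $i=1,2,3$, take a critical move $\delta^i$ of the fork in which $v''$ carries ends $i$ and 4. It has $D=2$. The second part of Lemma 4.1 shows that its direction $d_i$ at $v''$ has norm 2, and that its direction at $v'$ vanishes on a positive terminal. By (3) and our standing assumption, the latter direction is zero. Since $vu$ is unused, (CS) shows that $u$ also moves in direction $d_i$.

Form $N^*$ by deleting $v$ and $vu$, attaching end $i$ to a new node $z_i$, and joining $z_1,z_2,z_3$ by a triangle of capacity $1/2$. The above multiflow lifts to $N^*$, and multiflows of $N^*$ project to $N$. So the optimal value is unchanged.

Each $\delta^i$ gives an optimal potential $\sigma^i$ of $N^*$, with $z_i$ and $u$ at $p+\varepsilon d_i$ and the other two new nodes at $p$. For small $\lambda>0$, the potential
$$\rho^*=\pi\big((1-2\lambda)\sigma^1+\lambda\sigma^2+\lambda\sigma^3\big)$$
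is optimal and close to $\sigma^1$. Thus $u$ is free. Each $z_i$ is at $p$ plus a small positive multiple of $d_i$, so it is free too. Hence $(N^*,\rho^*)$ is standard with fewer lattice nodes, and induction applies.

### 6.2. A minimal fork has an opposite move

Let $\tau$ be this fork and $\delta$ the move. We may assume
$$1\le\|\delta'\|\le\|\delta''\|,\qquad D=\|\delta'\|+\|\delta''\|,\qquad cD=2.$$
Put $M=N^\tau(0)$ and $\sigma=\rho+\varepsilon\delta$. Let $q',q''$ be the new positions of $v',v''$. Choose $\varepsilon$ so small that the new height of the moved coordinates does not occur in $\rho$. Call it the *new level*.

We attach two legs, again called probes, to $v'$. Their permitted labels are as follows.

- If $\|\delta'\|=2$, choose $b'\in B(\delta')$ and $r'\in C(\delta')$.
- If $\|\delta'\|=1$ and $q'$ is mixed, choose a pair for $(q',\delta')$.
- If $\|\delta'\|=1$ and $q'$ is free, choose any two labels in $B(\delta')$, possibly equal. In this case $q'$ is interior to a maximal 1-face.

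Do the same at $v''$. All probes have positive length under $\sigma$. At each of the two nodes, the values of its direction on the two labels sum to 2.

Let $M'$ be $M$ with only the probes at $v'$, each of capacity 1. Define $M''$ similarly. Let $\overline M$ have all four probes, each of capacity $1/2$.

**Step 1. For all permitted labels, $\sigma$ is optimal for $M'$, $M''$ and $\overline M$.**

It suffices to treat $M'$. The argument for $M''$ is the same, and the cost in $\overline M$ is the average of the two costs.

Let $\gamma$ be a move at $\sigma$. Write $h$ for its slope in $M$, $\beta$ for the slope of the bridge length, and $\ell$ for the total slope of the two unit probes at $v'$. Since $\sigma$ is optimal for $N^\tau(c)$,
$$h+c\beta\ge0.\tag{8}$$
We must prove $h+\ell\ge0$.

*Opening moves.* Here $\ell\ge0$ by Lemma 2.4, $h$ is even, and $\beta\le\|\gamma'\|+\|\gamma''\|\le4-D$. If $h<0$, then (8) forces $D=2$, $c=1$, $\beta=2$ and $h=-2$. The move would then be tight in $N^\tau(1)$ and would free both nodes, contrary to our standing assumption.

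*Sliding moves at an old level.* Here $\beta=\ell=0$, and (8) suffices.

*Sliding moves at the new level.* Every moved node was non-free under $\rho$, and has even degree and integer capacities in $M$. So $h$ is even.

Put $e=1$ if $\gamma$ changes heights in the same sense as $\delta$, and $e=-1$ otherwise. Each chart coordinate of $\gamma'$ is zero or $e$ times that of $\delta'$. Hence
$$\gamma'=e\,\frac{\|\gamma'\|}{\|\delta'\|}\,\delta'\quad\text{on the support of }\delta',$$
and likewise at $v''$. Since $D=\|\delta'\|+\|\delta''\|$, this gives $\beta=e(\|\gamma'\|+\|\gamma''\|)$. By (3), it also gives $\ell\in\{0,2e\}$. Moreover, $\ell=0$ if $\gamma'=0$, and $\ell=2e$ if $\gamma'=e\delta'$.

If $e=1$, then $h\ge-c\beta\ge-2$. A negative $h$ forces $\beta=D$, so $\gamma'=\delta'$ and $\ell=2$. If $e=-1$, then $h\ge c\|\gamma'\|$, so $h\ge2$ whenever $\gamma'\ne0$. In both cases $h+\ell\ge0$. This completes Step 1.

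Along the original move $\delta$, the four probes of $\overline M$ contribute slope 2, which cancels $g=-2$. Therefore
$$\operatorname{val}(\overline M)=\operatorname{val}(N)+\tfrac12\sum_b p(b),\tag{9}$$
where the sum runs over the four probe labels.

In a half-integral optimum of $\overline M$, each probe lies on exactly one walk, of weight $1/2$. Call the partners at $v'$ $s_1,s_2$, and those at $v''$ $t_1,t_2$. By (CS), $\delta'(s_i)\le0$ and $\delta''(t_i)\le0$. The partners are positive at $q'$ or $q''$, respectively, and hence at $p$.

No walk joins two probes. At the same node, the direction values of their labels sum to 2 rather than 0. A walk from a probe at $v'$ to a probe labelled $s$ at $v''$ would give $q'(s)>q''(s)$ by (CS), whereas $\delta'(s)\le0\le\delta''(s)$.

**Step 2. We can choose the labels, a half-integral optimum of $\overline M$, and a stable set $L\supseteq A(\delta')$ of $K(p)$ with the following properties.**

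- **(a)** We have $s_1,s_2\in L$, and every terminal outside $L$ that is positive at $p$ is adjacent in $K(p)$ to $s_1$ or $s_2$.
- **(b)** If $\|\delta''\|=1$, then $L=A(\delta')$, and the analogue of (a) holds for $t_1,t_2$ and $A(\delta'')$.
- **(c)** If $\|\delta''\|=2$ and $L\cap C(\delta'')\ne\emptyset$, then the label $r''$ lies in $L$.

Suppose first that $\|\delta'\|=1$. Put $L=A(\delta')$, and choose $r''$ according to (c) if applicable. Declare the mixed nodes among $v',v''$ pending, with directions $\delta',\delta''$. Step 1 verifies the hypothesis of Lemma 5.1. That lemma and induction give a half-integral optimum. Properties (a) and (b) follow from (3) and (7). At a node in a maximal 1-face, use Lemma 2.2 in place of (7).

Now suppose $\|\delta'\|=\|\delta''\|=2$. Fix the labels at $v'$ and work in $M'$. Every node at $q'$ is quartic. Every node with a coordinate at the new level has even degree and integer capacities. By Lemma 4.2, we can successively replace every node at $q'$ by two nodes of degree two, keeping $\sigma$ optimal.

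Projecting back gives an optimum $f'$ of $M'$ in which all flow from the probe $r'$ starts along one trail. This trail consists of unit edges of length zero, followed by a unit item $e_0$ of positive length. The item $e_0$ is not the other probe, since $r'b'\notin K(q')$.

Subdivide $e_0$ by a new node $z$ at $q'$, in all the networks under consideration. Keep the name $e_0$ for its part of positive length. Let $W$ be the zero-length part of the trail, from $v'$ to $z$.

If $e_0$ is a leg, let $I$ consist of its label. If its other end is at a point $\tilde q$, put
$$I=\{s:q'(s)>\tilde q(s)\}.$$
The set $I$ is stable in $K(q')$. By (CS), any walk of an optimal multiflow that leaves $z$ along $e_0$ ends in $I$. The flow $f'$ shows that $I\cap C(\delta')\ne\emptyset$.

By Lemma 2.3, this intersection lies in one nonadjacency class $\Pi$ of $C(\delta')$. Put $L=A(\delta')\cup\Pi$, which is stable. Now choose the labels at $v''$ according to (c), and take an optimum $f''$ of $M''$.

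Form $M^*$ from $\overline M$ by lowering the capacities on $W$ to $1/2$ and moving the probe $r'$ to $z$. The cost of $\sigma$ is unchanged. The multiflow $(f'+f'')/2$ becomes feasible in $M^*$ once $W$ is removed from the walks that start at this probe. Hence $\sigma$ is optimal for $M^*$.

Only free nodes were affected, and their degrees are still integers. Thus $(M^*,\sigma)$ is standard, and induction gives a half-integral optimum.

At $z$, the item $e_0$ is saturated, and the other two items have capacity $1/2$. No walk turns back along $e_0$, because it has positive length. So the walk from the probe leaves along $e_0$, and its partner lies in $\Pi$. Extend this walk back along $W$ to obtain a half-integral optimum of $\overline M$. The other partner at $v'$ lies in $A(\delta')$. Lemma 2.3 now gives (a).

**Step 3. The four walks can be reconnected.**

We claim that $t_1,t_2\notin L$, and that each member of $L$ is adjacent in $K(p)$ to $t_1$ or $t_2$.

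If $\|\delta''\|=1$, this follows from (b) and $A(\delta')\cap A(\delta'')=\emptyset$.

If $\|\delta''\|=2$, number the partners so that $t_1\in A(\delta'')$, while $t_2\in C(\delta'')$ is adjacent to $r''$. By (1), some terminal $s$ has $\delta''(s)-\delta'(s)=D$. It lies in $A(\delta')\cap B(\delta'')$. By Lemma 2.3 it is adjacent to all of $A(\delta'')$, so $L\cap A(\delta'')=\emptyset$.

The members of $L\cap B(\delta'')$ are adjacent to $t_1$. If $L\cap C(\delta'')$ is nonempty, it lies in the nonadjacency class of $r''$ by (c). Its members are then all adjacent to $t_2$. In either case $t_2\notin L$. This proves the claim.

By the claim and (a), the bipartite graph of adjacencies between $s_1,s_2$ and $t_1,t_2$ has no isolated vertex. Having two vertices on each side, it has a perfect matching.

Delete the probes, identify $v'$ with $v''$, and join the four walks according to this matching. Both the old and the new end pairs are edges of $K(p)$. The value therefore decreases by exactly $\frac12\sum_b p(b)$. By (9), we have a half-integral optimum of $N$. This proves Theorem 3.3. ∎

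## 7. The main results

### Proof of Theorem 1

We may assume $\mu\ne0$. Attach to each terminal $s$ a leg labelled $s$, with capacity equal to its degree. This does not change the problem, and all degrees and leg capacities are even. Take an optimal potential $\rho$.

We eliminate the legs of length zero one at a time. Throughout, capacities remain integral, non-free nodes have even degree, and legs of length zero have even capacity. Such legs do not affect the parity calculation in Lemma 3.2.

Let a leg at $v$ labelled $s$ have length zero. Lower its capacity to the least value $c$ that keeps $\rho$ optimal. If $c=0$, delete it. Otherwise, Lemma 3.1 gives a move with
$$\delta_v(s)>0,\qquad g+c\,\delta_v(s)=0,$$
where $g$ is the slope without this leg. In a chart for $\delta_v$, the equation $\rho_v(s)=0$ gives $x\pm y\in8\mathbb Z$, or $x\in8\mathbb Z$ in dimension one. So $v$ is lattice or free.

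If $v$ is lattice, then $g$ is even. Either $\delta_v(s)=1$ and $c$ is even, or $\delta_v(s)=2$, $c$ is an integer, and the move makes $v$ free.

If $v$ is free, changing both heights in the same sense preserves this value of $x\pm y$. Hence $\delta_v(s)=1$, and $c$ is an integer.

Apply the move. The leg now has positive length, and the invariants hold. Eventually the network is admissible, and Theorem 3.3 applies. The quarter-integral statement follows by doubling the capacities. ∎

### Proof of Corollary 2

The case $\dim T\ge3$ is Hirai's theorem [2], and the case of a point is trivial. By Theorem 1, it suffices to prove integrality when $T$ is a path and to force an even denominator otherwise.

Suppose $\dim T=2$. Take an interior point $p$ of a 2-face, and edges $s_1t_1,s_2t_2$ in the two bipartite components of $K(p)$. Attach $s_1,s_2,t_1,t_2$, in this cyclic order, to a unit 4-cycle by unit edges. Splitting each of the two commodities equally around the cycle attains the cost of the constant potential $p$. By (CS), every optimum sends one unit of each commodity. The four capacity constraints then force the equal splitting.

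Suppose $\dim T=1$. As a retract of a convex set, $T$ is a tree. By Lemmas 2.1 and 2.2, nonadjacency is an equivalence relation on the positive terminals at any point $p$. The nonzero directions correspond bijectively to its classes through $\delta\mapsto A(\delta)$. Indeed, $B(\delta)$ is the neighbourhood of $A(\delta)$ and contains all other positive terminals. Conversely, any class gives a direction by lowering it, raising its neighbours and applying $\pi$.

At a branch point there are therefore three pairwise adjacent positive terminals. The unit star on them has a unique optimum, with three paths of weight $1/2$.

If $T$ is a path, identify it with an interval. The description of directions shows that $p(s)$ is the distance from $p$ to a subinterval $[l_s,r_s]$. It also shows that $\mu(s,t)$ is the distance between the corresponding subintervals. The $\mu$-problem is then a single-commodity flow problem, with cost $r_s$ per unit supplied at $s$ and revenue $l_t$ per unit delivered at $t$. It has an integral optimum. ∎

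### Proof of Corollary 3

Add to $H$ a new terminal $*$ adjacent to all others. This preserves (P). Let $\mu$ be the resulting 0–1 weight.

We check that $\dim T_\mu\le2$, as is also shown in [2]. Otherwise, a generic point of a face of dimension at least three has edges $s_it_i$ in three bipartite components, with
$$0<p(t_1)<p(t_2)<p(t_3)<1/2,\qquad p(s_i)=1-p(t_i).$$
The sets $\{t_1,t_2,t_3\}$, $\{t_1,t_2,s_3\}$ and $\{t_1,s_2\}$ are stable in the commodity graph. Maximal stable sets containing them violate (P).

Join each of the $k$ odd-degree terminals of $G$ to $*$ by a unit edge. The new graph is Eulerian, and its optimum is at least the old optimum plus $k$. Take a half-integral optimum by Theorem 1, and delete the paths that use new edges. This loses at most $k$ and leaves a half-integral optimum in $G$. ∎

### Proof of Corollary 4

Replace each terminal by a new pendant terminal, attached with capacity equal to its total demand. The Euler condition makes all old nodes even. The graph $K_3+K_3$ satisfies (P), so Corollary 3 gives a half-integral maximum multiflow.

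Feasibility implies that this multiflow saturates every pendant edge. In a triangle, the three totals at the vertices determine the three amounts on the edges. Hence the multiflow meets the demands. ∎

### Sharpness

For completeness, we give an instance for $K_3+K_3$ that requires quarters. All capacities are 1, and indices are taken modulo 3.

Join two nodes $o,o'$ by three paths $o\,x_j\,y_j\,z_j\,o'$. Attach terminals by the edges $a_jx_j$, $a_{j+1}z_j$ and $b_jy_j$. Add one further node adjacent to $b_1,b_2,b_3$. Put demand 1 on each edge of the triangles $a_1a_2a_3$ and $b_1b_2b_3$.

The instance is feasible. Send $1/2$ between each $b$-pair through the extra node, and $1/2$ from $a_j$ to $a_{j+1}$ through $y_j$. Send $1/4$ of every demand through each of $o$ and $o'$.

In any solution, the terminal edges are saturated and no path passes through a terminal. The twelve edges of the three $o$–$o'$ paths must therefore carry three units of $a$-flow and $3/2$ units of $b$-flow. Each such $a$-path uses at least two of these edges, and each such $b$-path uses at least four. Since $3\cdot2+\frac32\cdot4=12$, all these paths are shortest and all twelve edges are saturated.

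The edges $x_jy_j$ and $y_jz_j$ carry equal amounts of $a$-flow. Hence exactly half a unit from $b_j$ goes toward $o$, for every $j$. Each of the three $b$-paths through $o$ must then have weight $1/4$.

The maximum multiflows of this graph are exactly these solutions. So both the feasibility problem and the maximization problem for $K_3+K_3$ have fractionality exactly 4. Doubling the instance shows that half-integrality cannot be improved in the Eulerian statements.
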